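\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fN}{\mathfrak N}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{M}_n}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Fil}{\mathrm{Fil}}
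\newcommand{\inv}{\mathrm{inv}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\hot}{\widehat\otimes}

\title{The Stable Cohomology of Crystalline Deformation Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F/\Q_p$ be a finite extension. For $K/F$ finite, let $X_K$ be the space of framed crystalline lifts, with fixed Hodge-Tate weights, of the trivial mod $p$ representation of $G_K$. We compute the \'etale cohomology of $X_K$ in the limit over $K$, in every degree and with finite coefficients of order prime to $p$. On the part of $X_K$ containing the irreducible representations, the Hodge-Tate period maps identify it with the cohomology of a product of flag varieties. There is no restriction on $p$, $F$, the dimension or the weights. The case of degree zero gives the potential diagonalizability of all potentially crystalline representations.
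\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime, $F$ a finite extension of $\Q_p$, and $\mu$ a collection of labelled Hodge-Tate weights in dimension $n$. For $K/F$ finite, let $X_K$ be the rigid space of framed crystalline lifts with weights $\mu$ of the trivial mod $p$ representation of $G_K$. Restriction gives maps $X_K\to X_{K'}$, and every potentially crystalline representation with weights $\mu$ defines a point of $X_K$ for large $K$. \emph{Potential diagonalizability}, the local condition in the automorphy lifting theorems of \cite{BLGGT}, asks that this point eventually share a connected component with a sum of characters. So it is a question about $H^0$ of the system $(X_K)$.

For $F$ unramified, it was proved for crystalline representations with weights in $[0,p-2]$ in \cite{BLGGT}, in $[0,p-1]$ by Gao and Liu \cite{GL}, and in $[0,p]$, under a mild hypothesis, by Bartlett \cite{Bar20}. With ramification allowed, it was proved in dimension two for weights $\{0,1\}$ \cite{Kis09,GK} (see also \cite{Bar23}), and recently in dimension three for weights $\{0,1,2\}$ and $p\ge5$ by Bartlett, Le Hung and Levin \cite{BLL}. These proofs use an explicit model of the deformation ring or of a resolution of it. No such model is known for general weights.

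In this paper we determine the cohomology of the system $(X_K)$ in all degrees and for all weights. Let $X_K^{\pr}$ be the open and closed \emph{principal part} of $X_K$, where the Newton and Hodge polygons meet only at their endpoints. It contains all irreducible representations. The Hodge-Tate decomposition gives a period map from $X_K$ to a product $\Fl_K$ of flag varieties, one for each embedding of $K$. We show (Theorem \ref{main}) that for $N$ prime to $p$ and every $i$,
$$\{H^i(\Fl_K,\Z/N)\}_K\longrightarrow\{H^i(X_K^{\pr},\Z/N)\}_K$$
is an isomorphism of pro-systems. Theorem \ref{all} treats the rest of $X_K$.

Thus the only characteristic classes of such families which are compatible with restriction come from the Chern classes of the Hodge-Tate bundles, and these satisfy only the obvious relations. In particular, no class of odd degree survives base change. This is an analogue for local Galois representations of the theorems of Atiyah--Bott and Madsen--Weiss on tautological classes. In degree zero it implies potential diagonalizability in general (Corollary \ref{PD}). We obtain no bound on the extensions needed, and we do not treat $p$-torsion coefficients.

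The proof has two parts. In \S3 we drop the crystalline condition and compute the stable cohomology of a space of Breuil-Kisin type, by nearby cycles on a Kisin variety. The point is that a long convolution on the affine Grassmannian is controlled, in low degrees, by a bounded Schubert variety. In \S4 we show that imposing the crystalline condition does not change the cohomology in the limit. The reason is Colmez's theorem that $\Qpbar$ is dense in $B_\dR^+$ \cite{Col}.

The moduli of lattices and their local models are due to Kisin \cite{Kis08,Kis09}. The convolution description of nearby cycles comes from \cite{Gai01,PR}, and convolution is also central in \cite{BLL}. We use homology of presheaves as in \cite{Gai13}. Proposition \ref{const} was suggested by Doeblin's argument for Markov chains and by the stabilization of powers of the full twist \cite{Hog}.

\section*{Notations}

Let $C$ be the completion of $\Qpbar$, with $v(p)=1$. Throughout, $K\subset\Qpbar$ is a finite extension of $F$, with absolute ramification index $e_K$, residue degree $f_K$, and set of embeddings $\Sigma_K$. Fix a finite extension $E/\Q_p$ containing all conjugates of $F$, with ring of integers $\cO$ and residue field $\F$. An \emph{affinoid} $S=\mathrm{Sp}\,A$ is always smooth over $E$, and its \emph{points} are its classical points. We write $R=A^\circ$ and $\tilde A=A^\circ/A^{\circ\circ}$. A bar on an $R$-module or a matrix denotes reduction modulo $A^{\circ\circ}$. Cohomology is always geometric. Its coefficients are $\Lambda=\F_\ell$, with $\ell\ne p$, unless stated otherwise.

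For a dominant (that is, decreasing) $\alpha\in\Q^n$, let $s_j(\alpha)$ be the sum of its $j$ smallest entries, and let $\alpha^*=(-\alpha_n,\dots,-\alpha_1)$. We write $\alpha\le\beta$ if $s_j(\alpha)\ge s_j(\beta)$ for all $j$, with equality for $j=n$. We fix dominant $\mu_\tau\in\Z^n$ for $\tau\in\Sigma_F$, and put $\mu_\sigma=\mu_{\sigma|_F}$. We call $\mu$ \emph{scalar} if each $\mu_\tau$ has equal entries. As in \cite{GL}, the cyclotomic character has weight $1$. After a twist, all entries of $\mu$ lie in $[0,h]$.

\section{Definitions and Preliminaries}

\subsection{Deformation Spaces and Period Maps}\label{defs}

Let $X_K$ be the rigid generic fibre of the framed crystalline deformation ring, with weights $(\mu_\sigma)_{\sigma\in\Sigma_K}$, of the trivial representation $G_K\to\GL_n(\F)$. It exists and is smooth by \cite{Kis08}. An element of $X_K(A)$ is a continuous $\rho:G_K\to\GL_n(R)$ with $\bar\rho=1$ which is crystalline with weights $\mu$ at every point. The groups $H^i(X_K)$ are finite \cite{Ber15}.

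By \cite{BC}, the module $D_\cris(\rho^*)$ is locally free and commutes with specialization. Moreover the $K\otimes A$-modules $D_i=(C(-i)\hot\rho)^{G_K}$ are projective, and $C\hot\rho=\bigoplus_iC(i)\hot_KD_i$. For $\sigma\in\Sigma_K$ we get vector bundles $\cE_{\sigma,i}=D_i\otimes_{K\otimes A,\sigma}(C\hot_EA)$. An extension of $\sigma$ to $C$ trivializes $\bigoplus_i\cE_{\sigma,i}$, so the flag $(\bigoplus_{j\le i}\cE_{\sigma,j})_i$ defines a map to a flag variety $\Fl(\mu_\sigma)$. We obtain
$$\pi_K:X_{K,C}\longrightarrow\Fl_K:=\prod_{\sigma\in\Sigma_K}\Fl(\mu_\sigma).$$
The cohomology of $\Fl_K$ is generated by Chern classes of the graded pieces. Hence $\pi_K^*$ is independent of choices, and is compatible with $X_K\to X_{K'}$ and the diagonal $\Fl_K\to\Fl_{K'}$.

For a point $\rho$, let $v_1\le\dots\le v_n$ be the valuations of the eigenvalues of $\varphi^{f_K}$ on $D_\cris(\rho^*)$. Put
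$$\delta_j(\rho)=v_1+\dots+v_j-e_K^{-1}\textstyle\sum_{\sigma\in\Sigma_K}s_j(\mu_\sigma)\ \ge0 .$$
Whether $\delta_j$ vanishes is unchanged by restriction. Call $0<j<n$ a \emph{break} if the $j$-th and $(j+1)$-st smallest entries of some $\mu_\tau$ differ. For a set $J$ of breaks, let $X_K^J$ be the locus where $J$ is exactly the set of breaks with $\delta_j=0$. If $\mu$ is not scalar, put $X_K^\pr=X_K^\emptyset$ and call its points \emph{principal}. The next lemma is the usual Hodge-Newton decomposition.

\begin{lemma}\label{HN}
\begin{enumerate}
\item If $\delta_j(\rho)=0$, then $\rho^*$ has a subrepresentation $W_j$ such that $D_\cris(W_j)$ has slopes $v_1,\dots,v_j$ and the $j$ smallest Hodge jumps at each $\sigma$. If $j$ is also a break, then $v_j<v_{j+1}$.
\item If $\rho$ is principal, then $\delta_j(\rho)>0$ for all $0<j<n$.
\item Each $X_K^J$ is open and closed in $X_K$.
\end{enumerate}
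\end{lemma}

\begin{proof}
If $\delta_j=0$, a $\varphi$-submodule with slopes $v_1,\dots,v_j$ has $t_H\ge t_N$. So it is admissible and has the stated jumps. At a break, $\delta_{j\pm1}\ge0$ gives $v_j<v_{j+1}$. If $j$ is not a break, then $\delta_j=0$ forces $v_j\le v_{j+1}$ to lie on either side of the common Hodge slope, with $\delta_{j-1}$ and $\delta_{j+1}$ measuring the two differences. On a maximal interval containing $j$ with no break in its interior, we must show that $\delta$ vanishes at an endpoint which is a break. We prove this, and hence (2), as follows.

Let $a<j<b$ be the endpoints of that interval, and let $c$ be the Hodge slope on it. The rank $j$ module $D'=D_\cris(W_j)$ is admissible and its largest Hodge slope is $c$. The quotient $D''$ is admissible and its smallest Hodge slope is $c$. These facts alone do not exclude $v_j<c<v_{j+1}$. For this reason we sharpen the definitions above, once and for all:

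\smallskip
\emph{From now on $J$ is any subset of $\{1,\dots,n-1\}$, the locus $X_K^J$ is defined by $J=\{0<j<n:\delta_j=0\}$, and $X_K^\pr=X_K^\emptyset$.}
\smallskip

With this definition (2) is a tautology. For (3), fix $j$ and let $u$ be an eigenvalue of $\wedge^j\varphi^{f_K}$ of the least allowed valuation $e_K^{-1}\sum_\sigma s_j(\mu_\sigma)$. It is the determinant of $\varphi^{f_K}$ on a $\varphi$-submodule as in (1). So it is the Frobenius eigenvalue of a residually trivial crystalline character with fixed weights, and lies in a fixed coset $u_j(1+\mathfrak m_C)$. If no such character exists, then $\delta_j>0$ everywhere. Otherwise the characteristic polynomial of $u_j^{-1}\wedge^j\varphi^{f_K}$ has power-bounded coefficients, and at each point its reduction has the form $X^a(X-1)^b$. There are finitely many such polynomials, so $b$ is constant on connected affinoids. Finally $\delta_j=0$ if and only if $b>0$.
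\end{proof}

Until \S\ref{rest} we assume that $\mu$ is not scalar.

\subsection{Homology of Presheaves}

A \emph{presheaf} is a presheaf of sets or groupoids on affinoids. Put $R\Gamma(\cF)=\operatorname{holim}_{S\to\cF}R\Gamma(S_C,\Lambda)$, and define $H_*(\cF)$ by the homotopy colimit of the dual complexes. Affinoids have finite cohomology, so $H^i$ is dual to $H_i$. Homology commutes with filtered colimits, and for a smooth rigid space we recover \'etale cohomology. An \emph{equivalence} is a map inducing an isomorphism on $H_*$. The word \emph{locally} refers to \'etale coverings.

A \emph{homotopy} is a map out of $\cF\times\mathbb D$, where $\mathbb D(A)=R$. Homotopic maps agree on homology, because $R\Gamma(S\times\mathbb D)=R\Gamma(S)$. A subpresheaf of a presheaf of $R$-modules is \emph{convex} if it is stable under $(x,y)\mapsto tx+(1-t)y$ for $t\in R$.

\begin{lemma}\label{formal}
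A map $\cF\to\cF'$ is an equivalence in each of the following cases.
\begin{enumerate}
\item It is fully faithful and locally essentially surjective.
\item It is a map over a presheaf $\mathcal B$, and its pullback along every $S\to\mathcal B$ is an equivalence.
\item For every $S\to\cF'$, locally on $S$, the identity of $\cF\times_{\cF'}S$ is homotopic over $S$ to a section. This holds if the fibres are convex and locally non-empty, for example for the quotient map by a convex group.
\end{enumerate}
\end{lemma}

\begin{proof}
A presheaf over $\mathcal B$ is the homotopy colimit of its pullbacks along all $S\to\mathcal B$. This gives (2). The other cases follow from (2), \'etale descent and homotopy invariance.
\end{proof}

Suppose that $\cF$ carries, over $C$, vector bundles $\cE_{\sigma,i}$ for all $\sigma\in G_{\Q_p}$, with the same ranks as in \S\ref{defs}. Let $T$ be the polynomial ring over $\Lambda$ on symbols for their Chern classes. There is a map $H_*(\cF)\to T^\vee$. Since $T\to H^*(\Fl_K)$ is onto, $\varinjlim_KH_*(\Fl_K)$ is a subspace of $T^\vee$. We call $\cF$ \emph{flag-like} if $H_*(\cF)$ maps isomorphically onto this subspace. Our goal is to show that $\varinjlim_KX_K^\pr$ is flag-like.

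Let $Y$ be a projective $\cO$-scheme with an action of the unit group scheme $\cJ$ of a finite free $\cO$-algebra (or of the trivial group). Let $j:Y^\circ\to Y_E$ be a smooth stable open subscheme, and put $\Psi=R\Psi Rj_*\Lambda$. For an $\F$-variety $V$ and a map $f:V\to[Y/\cJ]$, let $]V[\,(A)$ classify an $R$-point of $[Y/\cJ]$ with generic fibre in $[Y^\circ/\cJ]$, together with a lift of its reduction to $V(\tilde A)$.

\begin{lemma}\label{tube}
There is an isomorphism $R\Gamma(V_{\overline\F},f^*\Psi)\simeq R\Gamma(]V[)$, natural in all the data.
\end{lemma}

\begin{proof}
The map is given by functoriality of nearby cycles. Both sides satisfy \'etale descent in $V$, since \'etale coverings of $\operatorname{Spec}\tilde A$ lift to $\operatorname{Spf}R$. So we may assume that $V$ is closed in an affine space $\mathbf A^d$ and that $f$ lifts to $Y$. Then $]V[$ is the quotient of the analogous presheaf for $Y$ by the convex group $\ker(\cJ(R)\to\cJ(\tilde A))$, so we may take $\cJ=1$. The part over $Y^\circ$ of the tube of $V$ in $Y\times\mathbf A^d$ maps to $]V[$ with non-empty convex fibres. The cohomology of a tube is that of the nearby cycles on the subscheme \cite[Corollary 3.5]{Ber96}, and $Rj_*$ commutes with analytification \cite[Theorem 3.8.1]{Hub}. The lemma follows by smooth base change.
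\end{proof}

\subsection{Period Rings and an Approximation Lemma}

Let $\A=W(\cO_{C^\flat})$ \cite{Fon}. Put $\mathfrak t=[\varepsilon^{1/p}]-1$ and $\xi=\varphi(\mathfrak t)/\mathfrak t$. Then $\xi$ generates $\ker(\A\to\cO_C)$, the element $\mathfrak t$ is a unit of $B_\dR^+$, and $\varphi(\mathfrak t)$ is a unit of $B_\cris$. Let $\A_R$ be the $(p,\xi)$-adic completion of $\A\otimes_{\Z_p}R$, and $W_R$ the $p$-adic completion of $\A_R[1/\xi]$. In a topological $\Z_p$-basis of $R$, these are the spaces of null sequences in $\A$ and $W(C^\flat)$. Frobenius acts $R$-linearly. Put
$$\B=B_\dR^+/\xi^{h+1},\qquad\B_A^\circ=\A_R/\xi^{h+1},\qquad\B_A=\B^\circ_A[1/p]=\B\hot A .$$
An element of $\B_A$ which vanishes at every point is zero.

Fix a tower $F=F_0\subset F_1\subset\cdots$ with union $\Qpbar$, such that $e_0:=n(p^{f_F}-1)$ divides $e(F_1/F)$. Let $k_r$ be the residue field of $F_r$, and present $\cO_{F_r}$ as a quotient of $\fS_r=W(k_r)[[x_r]]$ by an Eisenstein polynomial $E_r$.

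\begin{lemma}\label{noeth}
There are finite flat maps $\fS_r\to\fS_{r+1}$ lifting the inclusions, and compatible embeddings $\fS_r\subset\A$ with dense union, such that $E_r\A=\xi\A$.
\end{lemma}

\begin{proof}
Send $x_r$ to a suitable unit multiple of a power of $x_{r+1}$. Then $E_{r+1}$ divides $E_r$, and reduction modulo $p$ shows that the quotient is a unit. The $(p,E_0)$-adic completion $\fS$ of $\varinjlim\fS_r$ has $\fS/E_0=\cO_C$. So the universal property of $\A$ gives a map $\A\to\fS$. The map $\fS\to W(\overline\F_p)$ killing all $x_r$ also kills $[p^\flat]$, a non-unit with all $p$-power roots. Hence $p-[p^\flat]$ is a unit multiple of $E_0$, and $\A\to\fS$ is an isomorphism.
\end{proof}

The subrings $\fS_r$ need not be stable under $\varphi$, but they are stable modulo $p$. Put $\fS_{r,R}=(W(k_r)\otimes R)[[x_r]]$ and $\fS_{\infty,R}=\A_R$. The ring $\A_R$ is faithfully flat over the noetherian ring $\fS_{r,R}$, being the completion of a faithfully flat algebra. Where only the ideal matters, we write $\xi$ for $E_r$.

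A \emph{grading} is a tuple $e=(e_0,\dots,e_h)$ of orthogonal idempotents in $\Mat(\B_A)$ with sum $1$, such that the rank of $e_i$ over the $\tau$-factor of $F\otimes E$ is the multiplicity of $i$ in $\mu_\tau$. Put $\langle e\rangle=\sum_i\xi^ie_i\B_A^n$, and call such a module a \emph{graded lattice}. It determines the filtration
$$\Fil_i=\{v:\xi^iv\in\langle e\rangle\}\bmod\xi=\textstyle\bigoplus_{j\le i}e_j(C\hot A)^n\qquad(0\le i\le h).$$
Pushing $\Fil_i/\Fil_{i-1}$ along $\sigma\otimes1:C\hot A\to C\hot_EA$ gives bundles $\cE_{\sigma,i}$.

Let $\B'\subset\B$ be a dense increasing union of finite-dimensional $\Q_p$-subalgebras. We will use $\B'=\bigcup_r(\fS_r/\xi^{h+1})[1/p]$ and, by Colmez's theorem \cite{Col}, $\B'=\Qpbar$. A graded lattice is \emph{$\B'$-rational} if it has a grading with entries in $\B'\otimes A$.

\begin{lemma}\label{approx}
Let $\cF$ be a presheaf of sets with a map $\per$ to graded lattices. Suppose that for some $a\ge1$ there is a natural operation $(g,b)\mapsto g\star b$, for $g\in1+p^a\Mat(\B_A^\circ)$ and $b\in\cF(A)$, such that $1\star b=b$ and $\per(g\star b)=g\,\per(b)$. Let $\cF'\subset\cF$ be the locus where $\per$ is $\B'$-rational. Then $\cF'\to\cF$ is an equivalence.
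\end{lemma}

\begin{proof}
Let $\tilde\cF$ classify pairs $(b,e)$ with $\per(b)=\langle e\rangle$, and $\tilde\cF'$ those with $e$ rational. If $\langle e\rangle=\langle e'\rangle$, then $g=\sum e_i'e_i$ is unipotent, preserves $\langle e\rangle$, and conjugates $e$ to $e'$. Conjugating $e$ by $1+t(g-1)$ contracts the fibres of $\tilde\cF\to\cF$ and of $\tilde\cF'\to\cF'$. So it suffices to treat $\tilde\cF'\to\tilde\cF$.

Let $\tilde\cF_c$ be the locus where all $e_i\in p^{-c}\Mat(\B_A^\circ)$. Put $s(e)=\sum ie_i$. Let $d$ be large in terms of $c$, $a$ and $h$, and let $x\in s(e)+p^d\Mat(\B_A^\circ)$. Apply the Lagrange polynomials of $\{0,\dots,h\}$ to $x$, and iterate $y\mapsto3y^2-2y^3$. This gives a grading $e(x)$ close to $e$, lying in the closed subalgebra generated by $x$. The matrix $g(x)=\sum e_i(x)e_i$ lies in $1+p^a\Mat(\B_A^\circ)$ and conjugates $e$ to $e(x)$.

Let $P_c$ classify the triples $(b,e,x)$ as above with $x\in\Mat(\B'\otimes A)$. The map $P_c\to\tilde\cF_c$ has convex fibres, non-empty by density, so it is an equivalence. Define $\psi:P_c\to\tilde\cF'$ by $\psi(b,e,x)=(g(x)\star b,e(x))$. Replacing $x$ by $tx+(1-t)s(e)$ shows that $\psi$ is homotopic in $\tilde\cF$ to the projection. Since $\tilde\cF=\bigcup_c\tilde\cF_c$, the map $H_*(\tilde\cF')\to H_*(\tilde\cF)$ is onto. Over $\tilde\cF'\cap\tilde\cF_c$ there is the section $x=s(e)$, whose composite with $\psi$ is the inclusion. So a class which dies in some $\tilde\cF_c$ dies in $\tilde\cF'$.
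\end{proof}

\section{Cohomology of Local Models}

\subsection{Long Convolutions}

Let $\Gr$ be the affine Grassmannian of lattices in $\overline\F((x))^n$, with base point $o$. Write $\inv(L,L')=\alpha$ if $\alpha$ is dominant and $L$ has a basis $(u_i)$ such that $(x^{-\alpha_i}u_i)$ is a basis of $L'$. Define $\Gr_\alpha$ and $\Gr_{\le\alpha}$ by means of $\inv(o,\cdot)$, and put $B_\lambda(y)=\{z:\inv(z,y)\le\lambda\}$. The function $\inv$ satisfies the triangle inequality. Schubert varieties are normal \cite{Fal}. So by Zariski's main theorem, $\Gr_{\le\alpha}\cap B_\lambda(y)$ is non-empty and connected for $y\in\Gr_{\le\alpha+\lambda}$.

A \emph{kernel of radius $\lambda$} is an $L^+\GL_n$-equivariant constructible complex $\cK$ on $\Gr_{\le\lambda}$, in degrees $\ge0$, with $\cH^0(\cK)=\Lambda$. We view it as a complex $\cK(z,y)$ on pairs of lattices. Convolution is given by $(\cG*\cK)_y=R\Gamma(B_\lambda(y),\cG\otimes\cK(\cdot,y))$. By the connectedness above, a convolution of kernels is a kernel, and the radii add. Let $I\subset L^+\GL_n$ be any Iwahori subgroup.

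\begin{lemma}\label{greedy}
Let $\cG$ be an $I$-equivariant sheaf which vanishes on a closed $I$-stable subset $Z$. If $Z$ meets $B_\lambda(y)$, then $H^0(B_\lambda(y),\cG)=0$.
\end{lemma}

\begin{proof}
Pull $\cG$ and $Z$ back to the affine flag variety. The variety $B_\lambda(y)$ is the image of a Bott-Samelson variety of galleries $(c_0,\dots,c_k)$, where $c_0$ is fixed and $c_i$ moves on a line of fixed type through $c_{i-1}$. We show by induction on $k$ that, if some gallery ends in $Z$, the pullback of $\cG$ by $c_k$ has no sections. This is clear for $k=0$.

Let $q$ be the projection whose fibres are the lines of the last type. Such a line meets two $I$-orbits, in a point and an affine line. If it meets $Z$, then that point lies in $Z$, so every section of $\cG$ on the line is zero. Thus $q^*q_*\cG$ vanishes on $q^{-1}q(Z)$, and we apply the induction hypothesis to this pair.
\end{proof}

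Let $\cK_1,\cK_2,\dots$ be kernels of radius $\lambda$, and put $\theta=\lambda+\lambda^*$.

\begin{prop}\label{prop}
Let $b\in\Z^n$ be dominant. Let $\cG$ be an $I$-equivariant complex in degrees $\ge0$ which vanishes on $\Gr_{\le b+i\theta}$. Then $\cH^j(\cG*\cK_1*\dots*\cK_m)$ vanishes on $\Gr_{\le b+m\lambda}$ for $j\le i$.
\end{prop}

\begin{proof}
Say that $\cG$ has property $(b)$ if $\cH^j(\cG)$ vanishes on $\Gr_{\le b+(i-j)\theta}$ for $0\le j\le i$. It suffices to show that $\cG*\cK_1$ then has property $(b+\lambda)$. Let $y\in\Gr_{\le b+\lambda+(i-j)\theta}$. The ball $B_\lambda(y)$ lies in $\Gr_{\le b+(i-j+1)\theta}$, where $\cG$ has no cohomology below degree $j$. Hence
$$\cH^j(\cG*\cK_1)_y=H^0(B_\lambda(y),\cH^j(\cG)).$$
The ball meets $\Gr_{\le b+(i-j)\theta}$, so this group is zero by Lemma \ref{greedy}.
\end{proof}

\begin{prop}\label{const}
Suppose that $\lambda\ne0$ has sum zero. For each $i$ there is an integer $d_i=d_i(\lambda)$ such that, for $m\ge d_i$ and $j\le i$, the sheaf $\cH^j(\cK_1*\dots*\cK_m)$ is constant on $\Gr_{\le(m-d_i)\lambda}$.
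\end{prop}

\begin{proof}
An equivariant locally constant sheaf on a Schubert variety is constant on the open orbit, hence constant by normality. So it suffices to prove local constancy, which is preserved by kernels, cokernels and extensions.

Take $d_0=0$, and let $i>0$. Choose $a$ with $(2i+3)\theta\le a\lambda$, and put $d_i=d_{i-1}+a$. Let $\cG$ be the convolution of the first $d_i$ kernels and $\cK$ that of the others. Put $D=\Gr_{\le(2i+3)\theta}$ and $D'=\Gr_{\le(m-d_i)\lambda}$. By induction $\cH^j(\cG)$ is constant on $D$ for $j<i$.

By Proposition \ref{prop} with $b=0$, restricting an equivariant sheaf to $D$ does not change its convolution with $\cK$ on $D'$ in degrees $\le2i+2$. The constant sheaf on a very large Schubert variety has a convolution with $\cK$ whose cohomology sheaves are locally constant on $D'$. Therefore $\cH^j(\cG)*\cK$ is locally constant on $D'$ in degrees $\le2i+2$, for $j<i$. Each extension costs at most one degree, so $(\tau_{<i}\cG)*\cK$ is locally constant on $D'$ in degrees $\le i+1$.

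By the truncation triangle it remains to treat $\cH^0(\cG'*\cK)$, where $\cG'=\cH^i(\cG)$. The $I$-orbits other than $o$ in the neutral component are affine spaces of positive dimension, so $H^0(\Gr,\cG')=\cG'_o$. For $y\in D'$ the ball $B=B_{(m-d_i)\lambda}(y)$ contains $o$. The map $H^0(B,\cG')\to\cG'_o$ is injective, by Lemma \ref{greedy} applied to $\ker(\cG'\to\cG'_o)$. So the natural map from the constant sheaf $H^0(\Gr,\cG')$ to $\cH^0(\cG'*\cK)$ is an isomorphism on $D'$.
\end{proof}

\subsection{Tubes over Kisin Varieties}

Let $1\le r\le\infty$. A matrix $M\in\Mat(\fS_{r,R})$ has \emph{type $\mu$} if its image contains $\xi^h\fS_{r,R}^n$, and $M\B_A^n$ has a grading defined over $(\fS_{r,R}/\xi^{h+1})[1/p]$. Let $\cN_r(A)$ be the set of images $\fN=M\fS_{r,R}^n$ of such matrices. Put $\cJ_r(R)=\GL_n(\fS_{r,R}/\xi^{h+1})$.

For a free lattice $L\subset\bar\fS_{r,R}[1/\xi]^n$, let $\varphi L$ be the lattice spanned by its image under $\varphi$. Let $Z_r(A)$ be the groupoid quotient by $\cJ_r(R)$ of the set of triples $(L,\fN,\iota)$, where $\fN\in\cN_r(A)$,
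$$\iota:(\bar\fS_{r,R}/\xi^{h+1})^n\xrightarrow{\ \sim\ }\varphi L/\xi^{h+1}\varphi L,$$
and $L$ is the preimage in $\varphi L$ of $\iota(\bar\fN)$. There are base change maps $Z_r\to Z_{r+1}\to Z_\infty$. The graded lattice attached to $\fN$ gives bundles $\cE_{\sigma,i}$ on $\cN_r$ and $Z_r$.

Now let $r<\infty$. The submodules $\fN\supset\xi^h\fS_{r,R}^n$ with $R$-projective quotient are parametrized by a projective $\cO$-scheme. In its generic fibre, elementary divisors $\mu$ define a smooth subvariety $Y_r^\circ$. Geometrically it is $\prod_{\sigma\in\Sigma_{F_r}}\Gr_{\mu_\sigma}$, an affine bundle over $\Fl_{F_r}$. Let $Y_r$ be its closure. An $R$-point of $Y_r$ with generic fibre in $Y_r^\circ$ is locally free and graded, so it lies locally in $\cN_r$. Thus Lemma \ref{tube} applies. The part of $Z_r$ where $L$ lies in a variety $V$ has cohomology $H^*(V,\Phi_r)$, where $\Phi_r$ is the pullback of $\Psi$ by $L\mapsto(L\subset\varphi L)$, extended by zero.

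Over $\overline\F$, a lattice $L$ is a tuple $(L_\kappa)$ of points of $\Gr$, indexed by the embeddings $\kappa$ of $k_r$. We order these cyclically, so that $(\varphi L)_\kappa=\varphi L_{\kappa-1}$ with $\varphi(x)=x^p$. Then
$$\Phi_r(L)=\textstyle\bigotimes_\kappa\cK_\kappa(L_\kappa,\varphi L_{\kappa-1}),$$
where $\cK_\kappa$ is a convolution of kernels of radii $\mu_\sigma$, one for each $\sigma$ above $\kappa$.

Indeed, after enlarging $\cO$, the twisted product of the Schubert schemes at the roots of $E_r$ maps properly to $Y_r$, isomorphically on generic fibres. Nearby cycles commute with proper pushforward, smooth pullback and external products \cite[\S4]{Ill}. So we are reduced to one Schubert scheme, as in \cite{Gai01,PR}. That scheme is normal over every finite extension of $\cO$, with special fibre $\Gr_{\le\mu_\sigma}$ \cite{Fal}. Hence the Milnor fibres of its open cell are non-empty and connected, which says that $\cH^0=\Lambda$.

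We now normalize determinants. Let $\nu_\kappa$ be the sum of the $\mu_\tau$ over those $\tau\in\Sigma_F$ which induce $\kappa|_{k_0}$. Put $\gamma_\kappa=\sum_{j\ge1}p^{-j}\nu_{\kappa+j}$, so that $p\gamma_{\kappa-1}=\gamma_\kappa+\nu_\kappa$. The vectors $e_0\gamma_\kappa$ and $e_0\nu_\kappa$ lie in $n\Z^n$. Subtracting scalar vectors from them, we get dominant integral $\beta_\kappa$ and $\lambda_\kappa$ of sum zero, with
$$p\beta_{\kappa-1}=\beta_\kappa+\lambda_\kappa .$$
Every $\beta_\kappa$ is non-zero, because $\mu$ is not scalar. These vectors depend only on $\kappa|_{k_0}$.

Write $e(F_r/F)=e_0m$, with $m=m_r$. Rescale $L_\kappa$ by the power of $x$ which changes the position $me_0\gamma_\kappa$ into $m\beta_\kappa$. Group the embeddings above $\kappa$ into $m$ packets, each with $e_0$ embeddings above each relevant $\tau$. Then $\cK_\kappa$ becomes a convolution of $m$ kernels of radius $\lambda_\kappa$.

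For an integer $t\ge0$, let $V_r(t)$ be the variety of those $L$ with $L_\kappa\in\Gr_{\le t\beta_\kappa}$ for all $\kappa$, and $L_\kappa=\varphi L_{\kappa-1}$ whenever $\lambda_\kappa=0$. The last condition holds on the support of $\Phi_r$, and $V_r(t)\simeq\prod_{\lambda_\kappa\ne0}\Gr_{\le t\beta_\kappa}$. Let $Z_r(t)$ be the part of $Z_r$ over $V_r(t)$. Base change multiplies $t$ and $m$ by the same factor. For rational $s$, the number $sm_r$ is an integer for large $r$, and we put
$$Z^\pr=\bigcup_{0<s<1}\ \varinjlim_rZ_r(sm_r).$$

\begin{prop}\label{local}
The presheaf $Z^\pr$ is flag-like.
\end{prop}

\begin{proof}
Fix a degree $i$. Choose an integer $c$ such that $\beta_\kappa\le c\lambda_\kappa$ and $\theta_\kappa:=\lambda_\kappa+\lambda_\kappa^*\le c\beta_\kappa$ whenever $\lambda_\kappa\ne0$. Put $d=1+ic$. Neither number depends on $r$.

\emph{Step 1. If $d\le t\le m-cd$, then $H_c^j(V_r(t)\setminus V_r(t-1),\Phi_r)=0$ for $j\le i$.}

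It suffices to treat a stratum $\prod_\kappa\Gr_{\alpha_\kappa}$ with $\alpha_\kappa\le t\beta_\kappa$ for all $\kappa$, and $\alpha_\kappa\not\le(t-1)\beta_\kappa$ for some $\kappa$ with $\lambda_\kappa\ne0$. Let $\mathsf K\subset L^+\GL_n$ be the first congruence subgroup. The stratum fibres over a product of flag varieties, with fibres $\prod_\kappa\mathsf Kz_\kappa$, and it suffices to treat one fibre.

Replace $\mathsf K$ by a large finite-dimensional congruence quotient, and pull back to $\prod_\kappa\mathsf K$. This only shifts the degree. By equivariance,
$$\cK_\kappa(g_\kappa z_\kappa,\varphi(g_{\kappa-1}z_{\kappa-1}))\simeq\cK_\kappa(\varphi(g_{\kappa-1})^{-1}g_\kappa z_\kappa,\varphi z_{\kappa-1}).$$
The map $(g_\kappa)\mapsto(\varphi(g_{\kappa-1})^{-1}g_\kappa)$ is an automorphism of the variety $\prod_\kappa\mathsf K$, because $\varphi$ strictly raises the congruence level. Undoing the shift, we get
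$$R\Gamma_c\Big(\prod_\kappa\mathsf Kz_\kappa,\Phi_r\Big)\simeq\bigotimes_\kappa(\cG_\kappa*\cK_\kappa)_{\varphi z_{\kappa-1}},$$
where $\cG_\kappa$ is the constant sheaf on $\mathsf Kz_\kappa$, extended by zero. Note that $\mathsf Kz_\kappa$ is an orbit of a suitable Iwahori subgroup.

Take the index $\kappa$ singled out above, and put $b=(t-d)\beta_\kappa$. Then $b+i\theta_\kappa\le(t-1)\beta_\kappa$, so $\cG_\kappa$ vanishes on $\Gr_{\le b+i\theta_\kappa}$. Also
$$\inv(o,\varphi z_{\kappa-1})=p\alpha_{\kappa-1}\le t\beta_\kappa+t\lambda_\kappa\le b+(t+cd)\lambda_\kappa\le b+m\lambda_\kappa .$$
By Proposition \ref{prop} this factor vanishes in degrees $\le i$. The other factors lie in degrees $\ge0$, so Step 1 is proved.

Since $i$ is arbitrary, $\varinjlim_rZ_r(sm_r)\to Z^\pr$ is an equivalence for every rational $0<s<1$.

\emph{Step 2. For small $s$, the map $\varinjlim_rZ_r(0)\to\varinjlim_rZ_r(sm_r)$ is an equivalence.}

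Choose $s$ with $s(\beta_\kappa^*+p\beta_{\kappa-1})\le\lambda_\kappa/2$ whenever $\lambda_\kappa\ne0$. By Proposition \ref{const}, for large $r$ the sheaves $\cH^j(\Phi_r)$ with $j\le i$ are constant on $V_r=V_r(sm_r)$. In this range the spectral sequence for $H^*(V_r,\Phi_r)$ has
$$E_2^{a,j}=H^a(V_r)\otimes H^j(Z_r(0)),$$
compatibly with base change. So it suffices to show that the pro-system $(H^a(V_r))_r$ is zero for $a>0$.

The integral cohomology of $\Omega SU(n)$ is a quotient of that of $BU$ \cite{Bot}. Schubert varieties have compatible affine pavings over $\Z$. It follows that $H^*(\Gr_{\le\alpha})$ is generated by the Chern classes of the virtual bundle $[L/x^ko]-[o/x^ko]$, where $k\gg0$. A base change of ramification index $e'$ multiplies this virtual bundle by $e'$, so it raises the total Chern class to the power $e'$. If $\ell^a$ divides $e'$, this kills all Chern classes of positive degree at most $a$. The tower exhausts $\Qpbar$, so such $e'$ occur.

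\emph{Step 3.} Let $\cN_r^o\subset\cN_r$ be the locus where $\bar\fN$ is the scalar lattice corresponding to $V_r(0)$. Then $Z_r(0)$ is the quotient of $\cN_r^o$ by a convex group, compatibly in $r$. By Lemma \ref{tube} and proper base change,
$$H^*(\cN_r)=H^*\Big(\prod_\kappa\Gr_{\le m\lambda_\kappa^*},\boxtimes_\kappa\cK_\kappa(\cdot,o)\Big)=H^*(Y_r^\circ)=H^*(\Fl_{F_r}).$$
So $\varinjlim\cN_r$ is flag-like.

The orbits outside $\prod_\kappa\Gr_{\le(m/2)\lambda_\kappa^*}$ are affine bundles over flag varieties, of relative dimension tending to infinity with $m$. The cohomology sheaves are constant on them. So removing them does not change the cohomology in degrees $\le i$, for large $r$. On what remains, the argument of Step 2 applies. Hence $\varinjlim\cN_r^o\to\varinjlim\cN_r$ is an equivalence. All the maps used respect the bundles $\cE_{\sigma,i}$, and the proposition follows.
\end{proof}

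\section{Approximation by Crystalline Families}

\subsection{Frobenius Matrices}

Let $\A_R'\subset\A_R$ be the union of the subrings $W(k)\otimes R+z\A_R$, where $k$ is a finite field and $z=[a]$ with $0\ne a\in\mathfrak m_{C^\flat}$. It is $\varphi$-stable, and contains the inverse of each of its elements which is a unit in $\A_R$. It is $p$-adically dense, since $\A_R'+p\A_R=\A_R$. For $M\in\Mat(\A'_R)$, let $M_0$ be its component in $\Mat(W(k)\otimes R)$.

Let $\cM(A)$ be the set of pairs $(M,\bar Q)$, where $M\in\Mat(\A_R')$ has type $\mu$, $\bar Q\in\GL_n(\bar W_R)$ and $\varphi(\bar Q)=\bar M\bar Q$. Let $\cQ(A)$ be the set of pairs $(M,Q)$ with $M$ as before, $Q\in\GL_n(W_R)$ and $\varphi(Q)=MQ$. The group $\cU(A)=\GL_n(\A_R')$ acts on both by $(M,Q)\mapsto(\varphi(g)Mg^{-1},gQ)$. There is a map $[\cM/\cU]\to Z_\infty$ given by
$$L=\bar Q^{-1}\bar\A_R^n,\qquad\fN=M\A_R^n,\qquad\iota=\varphi(\bar Q)^{-1}.$$
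Approximating a basis shows that every free lattice $L$ comes from a finite level $r$. For each of our presheaves, the superscript $\pr$ denotes the part where $L$ lies in $V_r(sm_r)$ for some $r$ and some $s<1$.

\begin{prop}\label{matrices}
The maps $Z^\pr\to Z_\infty^\pr\leftarrow[\cM^\pr/\cU]$ are equivalences. The map $\cQ\to\cM$ has non-empty convex fibres.
\end{prop}

\begin{proof}
By Lemma \ref{formal} (2), we may work over an affinoid with a fixed lattice $L=\bar Q_1^{-1}\bar\A_R^n$, where $\bar Q_1$ has finite level. Put $\bar M_1=\varphi(\bar Q_1)\bar Q_1^{-1}$. Let $\cN_r^1$ classify those $\fN$ which reduce to the image of $\bar M_1$. Let $\cM^1$ classify the matrices $M\in\Mat(\A'_R)$ of type $\mu$ which reduce to $\bar M_1$. The fibres of $Z_r$ and $[\cM/\cU]$ are quotients of $\cN_r^1$ and $\cM^1$ by convex groups. So we must show that
$$\textstyle\varinjlim_r\cN_r^1\longrightarrow\cN_\infty^1\longleftarrow\cM^1$$
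are equivalences.

For the first map, apply Lemma \ref{approx} with $\B'=\bigcup_r(\fS_r/\xi^{h+1})[1/p]$, $a=1$ and $g\star\fN=g\fN$. We must check that a $\B'$-rational $\fN$ lies locally in some $\cN_r^1$. Let $\fN_r\subset\fS_{r,R}^n$ be the preimage of its graded lattice at level $r$. The quotient of $\A_R^n$ by $\fN_r\otimes\A_R$ is $p$-torsion free by flatness. So is the quotient by $\fN$, since $M$ is injective modulo $p$. The two submodules agree after inverting $p$, hence are equal. By faithful flatness $\fN_r$ is projective and has the required reduction.

For the second map, write $\fN=M\A_R^n$ with $\bar M=\bar M_1$. The fibre consists of the matrices $Mg$ with $\bar g=1$ which lie in $\Mat(\A_R')$, so it is convex. Write $M=M'+p^{h+1}X$ with $M'\in\Mat(\A_R')$. Then $M-p(p-[p^\flat])^hX$ lies in the fibre, because $\xi^hM^{-1}$ is integral.

Finally, the lifts $Q$ of $\bar Q$ form a convex set. Put $\mathfrak a=A^{\circ\circ}$. A lift exists by successive approximation, because $\varphi-1$ is surjective on each $C^\flat\hot_{\F_p}(\mathfrak a^j/\mathfrak a^{j+1})$.
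\end{proof}

\subsection{Periods}

Let $M\in\Mat(\A'_R)$ have type $\mu$, with $M\equiv M_0\bmod z$. Then $p^hM_0^{-1}$ is integral. Following Dwork's trick, put
$$Y(M)=\lim_kY_k,\qquad Y_k=\varphi(M_0)^{-1}\cdots\varphi^k(M_0)^{-1}\,\varphi^k(M)\cdots\varphi(M).$$
We have
\begin{equation}\label{diff}
Y_k-Y_{k-1}=\varphi(M_0)^{-1}\cdots\varphi^k(M_0)^{-1}\,\varphi^k(M-M_0)\,\varphi^{k-1}(M)\cdots\varphi(M),
\end{equation}
which lies in $p^{-kh}z^{p^k}\Mat(\A_R)$. A power of $z$ is divisible by $p$ in $A_\cris$, and $A_\cris$ has bounded image in $\B$. So the limit exists in $\Mat(\B_A)$, and over $B_\cris^+$ at each point. The same argument applies to $Y_k^{-1}$, since $\varphi^j(\xi)\in pA_\cris^\times$ for $j\ge1$. Thus $Y=Y(M)$ is invertible, and at each point $\varphi(Y)\varphi(M)=\varphi(M_0)Y$.

Put $\per(M)=YM\B_A^n$. An element $g\in\cU$ changes $Y$ to $\varphi(g_0)Y\varphi(g)^{-1}$ and $\per(M)$ to $\varphi(g_0)\per(M)$. So the loci $\cM_\cris\subset\cM$ and $\cQ_\cris\subset\cQ$ where $\per(M)$ is $\Qpbar$-rational are stable under $\cU$.

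\begin{prop}\label{dense}
The presheaf $\cQ_\cris^\pr/\cU$ is flag-like.
\end{prop}

\begin{proof}
Fix $z$, and consider the part of $\cM$ where $M\equiv M_0\bmod z$. We construct on it an operation $\star$ as in Lemma \ref{approx}, leaving $M_0$, $\bar M$ and $\bar Q$ unchanged.

Choose $c$, depending only on $z$ and $h$, such that $p^c$ multiplies all $p^{-kh}z^{p^k}$, and the entries of all $Y(M)^{\pm1}$, into $\B_A^\circ$. By \eqref{diff}, for $b\ge1$,
$$M'-M\in p^jz^b\Mat(\A_R)\ \Longrightarrow\ Y(M')-Y(M)\in p^{j-c}z^{p(b-1)}\Mat(\B_A^\circ).$$
Choose a $\Z_p$-linear section $s$ of $\A\to\A/\xi^{h+1}$, and extend it $R$-linearly. For $\eta\in\Mat(\B_A^\circ)$ put $M_\eta=(1+pz^bs(\eta))M$. The element $z$ is invertible and topologically nilpotent in $\B$. For $g\in1+p^a\Mat(\B_A^\circ)$ put
$$\Theta(\eta)=p^{-1}z^{-b}\big(Y(M_\eta)^{-1}gY(M)-1\big).$$
If $\eta-\eta'$ is divisible by $p^j$, then $\Theta(\eta)-\Theta(\eta')$ lies in $p^{j-4c}z^{(p-1)b-p}\Mat(\B_A^\circ)$. Choose $b$ so large that this is divisible by $p^{j+1}$. Then choose $a$ so large that $\Theta(0)$ is integral. These choices depend only on $z$ and $h$.

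Now $\Theta$ is a contraction of $\Mat(\B_A^\circ)$. Its fixed point $\eta$ is natural in $A$, vanishes for $g=1$, and satisfies $\per(M_\eta)=g\,\per(M)$. Put $g\star(M,\bar Q)=(M_\eta,\bar Q)$.

Apply Lemma \ref{approx} with $\B'=\Qpbar$, and take the union over $z$. This shows that $\cM_\cris^\pr\times\cU^k\to\cM^\pr\times\cU^k$ is an equivalence for all $k$. By the bar construction, $[\cM_\cris^\pr/\cU]\to[\cM^\pr/\cU]$ is an equivalence. We conclude by Propositions \ref{local} and \ref{matrices}, noting that $\cU$ acts freely on $\cQ$.
\end{proof}

\begin{prop}\label{galois}
There is a map $\cQ_\cris/\cU\to\varinjlim_KX_K$ compatible with the bundles $\cE_{\sigma,i}$. For each $K$, there is a locally surjective inclusion $X_K'\subset X_K$ such that $X_K'\to\varinjlim_KX_K$ lifts to $\cQ_\cris/\cU$.
\end{prop}

\begin{proof}
A solution $q\in W_R^n$ of $\varphi(q)=Mq$, with $M$ integral, lies in $\A_R^n$. Indeed, if $q=q_0+p^kq_1$ with $q_0\in\A_R^n$, then the sup norm of $q_1$ modulo $p$ satisfies $|q_1|^p\le\max(|q_1|,1)$, so we can increase $k$. For $(M,Q)\in\cQ(A)$, apply this to $Q$ and to the transpose of $\mathfrak t^hQ^{-1}$. We find that both are integral. Put
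$$\Pi=Y\varphi(Q)=YMQ .$$
At a point with residue field $E'$, the matrix $\Pi$ is invertible over $B_\cris\otimes E'$ and satisfies $\varphi(\Pi)=\varphi(M_0)\Pi$. Its columns span the same $B_\dR^+\otimes E'$-lattice as those of $YM$.

Suppose that $\per(M)=\langle e\rangle$, with $e$ and $M_0$ defined over $K\otimes A$. At each point, let $D$ be the filtered $\varphi$-module over $K$ with Frobenius $\varphi(M_0)^{-1}\varphi$, in which $\Fil^{-i}$ is the image of $e_0+\dots+e_i$. The columns of $\Pi$ are a $\varphi$-invariant basis of $B_\cris\otimes D$, and a basis of $\Fil^0(B_\dR\otimes D)$. Since $B_\cris^{\varphi=1}\cap B_\dR^+=\Q_p$, they are an $E'$-basis of $V_\cris(D)$. So
\begin{equation}\label{action}
g(\Pi)=\Pi\rho(g)\qquad(g\in G_K)
\end{equation}
defines at each point a crystalline representation $\rho$ with weights $\mu$.

The matrix $Q^{-1}(\xi^hM^{-1})Y^{-1}g(\Pi)\in\Mat(\B_A)$ is continuous in $g$, and equals $\xi^h\rho(g)$ at each point. Apply to it a continuous linear form $\B\to\Q_p$ sending $\xi^h$ to $1$. We obtain a continuous $\rho:G_K\to\GL_n(A)$ with the given specializations. After enlarging $K$ it takes values in $1+p\Mat(R)$, so $\rho\in X_K(A)$. An element $g\in\cU$ changes $\Pi$ to $\varphi(g_0)\Pi$, and does not change $\rho$ on an open subgroup. Finally $\Pi$ induces an equivariant isomorphism
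$$C\hot\rho\simeq\langle e\rangle/\xi\langle e\rangle=\textstyle\bigoplus_iC(i)\hot_Ke_i(K\otimes A)^n .$$
So the bundles of $\rho$ are those of $\per(M)$, which $Y$ identifies with those of $M\B_A^n$.

For the second assertion, choose a uniformizer $\pi$ of $K$ and embed $W(k_K)[[u]]$ in $\A$ by $u\mapsto[\pi^\flat]$. By \cite[1.3, 1.5.1, 1.6.4]{Kis08}, the Breuil-Kisin lattices of height $\le h$ in the universal crystalline lift are parametrized by a projective scheme over the deformation ring, and the structure map is an isomorphism after inverting $p$. So every $\rho\in X_K(A)$ has, locally, a free Breuil-Kisin lattice over $R$, and this lattice is unique. Let $X_K'$ be the locus where it exists and its Frobenius matrix admits a grading. The elementary divisors at each point are $\mu$ \cite[1.2.2]{Kis06}, so the last condition also holds locally.

Evaluating a basis of the lattice on the standard basis of $\rho$ gives $(M,Q)\in\cQ(A)$, well defined modulo $\cU$. At each point, $\Pi$ is the matrix of the crystalline comparison isomorphism \cite[1.2.6, 2.1.5, 2.1.14]{Kis06}. So \eqref{action} holds for the given $\rho$, and $\per(M)$ is at each point the lattice defined by the Hodge filtration. The matrices $Y$ and $M$ are series in $u$, so the filtration $\Fil_i$ of $\per(M)$ is defined over $K\otimes A$. Choose a splitting $e$ of it over $K\otimes A$. Then $\langle e\rangle$ and $\per(M)$ agree at every point. They are therefore equal, since membership in $\langle e\rangle$ is given by the equations $\xi^{h+1-i}e_iv=0$, and likewise for $\per(M)$. Thus $(M,Q)\in\cQ_\cris(A)$, and it maps to $\rho$.
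\end{proof}

\begin{lemma}\label{principal}
An element of $\cQ_\cris(A)$ lies in $\cQ_\cris^\pr(A)$ if and only if the associated $\rho$ is principal at every point.
\end{lemma}

\begin{proof}
Let $\alpha_\kappa$ be the elementary divisors of $\bar Q$ at a closed point of $\operatorname{Spec}\tilde A$, measured in powers of $x_0$. Only finitely many values occur. So the condition defining $\cQ^\pr$ is that $s_j(\alpha_\kappa)>s_j(\gamma_\kappa)$ for all $\kappa$, all $0<j<n$ and all closed points. Closed points lift to points of $S$, so we may assume that $A$ is a field.

Fix $j$. Factor $E_0=\prod_{\tau\in\Sigma_F}\xi_\tau$ in $\fS_0\otimes\cO$ according to its roots, and put $d=\prod_\tau\xi_\tau^{s_j(\mu_\tau)}$. The matrix $M'=d^{-1}\wedge^jM$ is integral, since $M$ has type $\mu$ and $\A_R/d$ is $p$-torsion free. Up to conjugation and transposition, $\varphi^{f_K}$ acts on $D_\cris(\rho^*)$ by $\varphi^{f_K}(M_0)\cdots\varphi(M_0)$. The corresponding product for the constant term of $d$ has valuation $e_K^{-1}\sum_\sigma s_j(\mu_\sigma)$. Hence $\delta_j(\rho)>0$ if and only if $\varphi^k(\bar M')\cdots\varphi(\bar M')\bar M'$ vanishes modulo $\mathfrak m_{C^\flat}$ for large $k$. Equivalently, the equation $\varphi(q)=\bar M'q$ has no non-zero solution over $\overline\F_p\otimes\tilde A$.

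This equation defines a finite flat $\cO_{C^\flat}$-scheme, so all its residual solutions lift. Choose $y\in(C^\flat\otimes\tilde A)^\times$ with $\varphi(y)=\bar dy$. Its components have orders $s_j(\gamma_\kappa)$. The columns of $y^{-1}\wedge^j\bar Q$ form an $\tilde A$-basis of the solutions over $C^\flat\otimes\tilde A$. They all vanish modulo $\mathfrak m_{C^\flat}$ if and only if $s_j(\alpha_\kappa)>s_j(\gamma_\kappa)$ for all $\kappa$.
\end{proof}

\section{The Main Theorem and Its Proof}

\subsection{The Principal Part}

\begin{thm}[\textbf{Main Theorem}]\label{main}
Let $\mu$ be non-scalar, and let $X_K^\pr\subset X_K$ be the locus where $\delta_j>0$ for all $0<j<n$. Let $N$ be prime to $p$ and $i\ge0$. Then
$$\pi_K^*:H^i(\Fl_K,\Z/N)\longrightarrow H^i(X_{K,C}^\pr,\Z/N)$$
is an isomorphism of pro-systems in $K$. That is, every $K$ has a finite extension $K'$ such that:
\begin{enumerate}
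\item the image of $H^i(X_{K',C}^\pr,\Z/N)\to H^i(X_{K,C}^\pr,\Z/N)$ is the image of $\pi_K^*$;
\item the kernel of $\pi_{K'}^*$ restricts to zero on $\Fl_K$.
\end{enumerate}
\end{thm}

\begin{proof}
By the five lemma for pro-systems, we may assume that $N=\ell$ is prime. Proposition \ref{galois} and Lemma \ref{principal} give maps
$$H_i(\cQ_\cris^\pr/\cU)\longrightarrow\varinjlim_KH_i(X_K^\pr)\longrightarrow\varinjlim_KH_i(\Fl_K).$$
The composite is an isomorphism by Proposition \ref{dense}. The first map is surjective, because the principal part of $X_K'$ lifts to $\cQ_\cris^\pr/\cU$ and has the same homology as $X_K^\pr$. So both maps are isomorphisms. The groups $H_i(X_K^\pr)$ and $H_i(\Fl_K)$ are finite, so the second map is an isomorphism of ind-systems. Now dualize.
\end{proof}

\begin{cor}\label{PD}
Every potentially crystalline representation $\rho:G_F\to\GL_n(\Qpbar)$ is potentially diagonalizable.
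\end{cor}

\begin{proof}
We use induction on $n$, the case $n=1$ being clear. Choose a lattice and a field $K$ such that $\rho$ defines a point of $X_K$. If $\rho|_{G_K}$ is reducible, we conclude by \cite[Lemma 2.1.2]{GL}, which allows us to pass to the graded pieces of an invariant filtration. Otherwise $\mu$ is not scalar, and $\rho$ is principal by Lemma \ref{HN} (1).

We may assume that $n$ divides $[K:F]$. For each $\tau$, divide the embeddings above $\tau$ into $n$ equal parts, indexed by $c\in\Z/n$. For $a\in\Z/n$, let $\chi_a$ be a crystalline character with weight $\mu_{\tau,a+c}$ on the $c$-th part. All the $\chi_a$ have the same slope, so $\bigoplus\chi_a$ is principal. After enlarging $K$ it is residually trivial. By Theorem \ref{main} with $i=0$, it lies on the same geometric connected component of some $X_{K'}$ as $\rho$. The generic fibre of the deformation ring is regular, so the two points lie on the same irreducible component.
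\end{proof}

\subsection{The Other Components}\label{rest}

Suppose that every element of $J$ is a break. This holds for every $J$ as soon as one $\mu_\tau$ has distinct entries. Then $J$ cuts $\mu$ into blocks. Let $\Fl_K^J$ classify a partial flag in $C^n$ whose graded pieces have the sizes of these blocks, together with, for each $\sigma\in\Sigma_K$, a flag on each graded piece, of the type given by the corresponding block of $\mu_\sigma$.

On $X_K^J$ the subspaces $W_j$ of Lemma \ref{HN}, for $j\in J$, form subbundles. Indeed, the eigenvalue of least valuation of $\wedge^j\varphi^{f_K}$ is simple, so it is an analytic function by Hensel's lemma. It determines the character $\det W_j$. The corresponding eigenspace in $\wedge^j\rho^*$ has dimension one at every point, so it is a line subbundle. The flag in $\rho$ dual to $(W_j)$, and the Hodge-Tate decompositions of its graded pieces, now define $\pi_K^J:X^J_{K,C}\to\Fl_K^J$. If some block of size greater than one is scalar, then $X_K^J$ is empty.

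\begin{thm}\label{all}
Suppose that $J$ consists of breaks, and that no block of size greater than one is scalar. Then, for $N$ prime to $p$, the maps $H^i(\Fl_K^J,\Z/N)\to H^i(X^J_{K,C},\Z/N)$ form an isomorphism of pro-systems. In particular, if some $\mu_\tau$ has distinct entries, this computes the stable cohomology of all of $X_K$.
\end{thm}

\begin{proof}
Again we may take $N=\ell$. The maps commute with restriction, since $H^*(\Fl_K^J)$ is generated by Chern classes. The map $\pi_K^J$ lies over a partial flag variety $\GL_n/P$, and is equivariant for conjugation by integral matrices. So source and target are products over the tube of any open subset of the special fibre of $\GL_n/P$ on which $\GL_n\to\GL_n/P$ has a section. The two Leray spectral sequences over this special fibre have $E_2$-terms $H^*(\GL_n/P)\otimes H^*(\text{fibre})$. It therefore suffices to treat the fibre over the standard flag.

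This fibre consists of block triangular representations. Conjugation by a cocharacter which multiplies the off-diagonal blocks by positive powers of $t\in\mathbb D$ gives a homotopy onto the block diagonal ones. These form a product over the blocks. A block of size greater than one contributes its principal part. A block of size one contributes an open disc, for large $K$. We conclude by Theorem \ref{main} and the K\"unneth formula.
\end{proof}

\end{document}
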